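\documentclass{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\W}{\mathbb W}\newcommand{\B}{\mathbb B}
\newcommand{\Aff}{\mathbb A}\newcommand{\ee}{\mathbf e}
\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}\newcommand{\cS}{\mathcal S}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Sk}{Sk}\DeclareMathOperator{\Hom}{Hom}
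\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\rk}{rk}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{Cyclotomic torsion in skein modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Kauffman bracket skein module of every compact oriented 3-manifold has only cyclotomic torsion over $\Q[A^{\pm1}]$. For a closed 3-manifold, the skein module has the same dimension at every value of $A$ which is not a root of unity. The statement about torsion also holds for the quantum gluing equations of an ideal triangulation, from which the quantum $A$-polynomial is computed. The proof uses quantum cluster charts and Faddeev's dilogarithm to exchange an algebraic parameter $e^{2\pi i\tau}$ for a transcendental one, $e^{2\pi i/\tau}$.
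\end{abstract}

\tableofcontents

\section{Introduction}

The Kauffman bracket skein module $\Sk(M)$ of an oriented 3-manifold is the $\Q[A^{\pm1}]$-module generated by framed links in $M$, subject to the two Kauffman relations. Each $A_0\in\C^\times$ gives a vector space $\Sk_{A_0}(M)$. At roots of unity these spaces are closely tied to the $\mathrm{SL}_2$-character variety, and can be infinite-dimensional. At transcendental values, for closed $M$, they all have the same finite dimension \cite{GJS}.

This paper is about the remaining values, the algebraic numbers which are not roots of unity. We show that, whatever the 3-manifold, none of them is special.

\paragraph{Torsion.} Hoste and Przytycki found that $\Sk(S^1\times S^2)$ has torsion killed by the polynomials $1-A^{2j+4}$ \cite{HP}. Many more examples are now known, see \cite{BD1,BLP}, and in those we are aware of the torsion is supported at roots of unity. Correspondingly, the dimension of $\Sk_{A_0}(M)$ for closed $M$ has been expected to be constant away from roots of unity; see the remark after Conjecture 1.1 of \cite{Jor}. The proofs of finiteness \cite{GJS,BD2,JR} are for a generic parameter, and do not give this.

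\paragraph{The quantum $A$-ideal.} The same question arises for knots. The quantum $A$-ideal is an annihilator in a skein module \cite{FGL,BJ}. Brown and Jordan \cite{BJ}, following Dimofte \cite{Dim}, compute a localised version of it by eliminating variables in a quantum torus. Elimination requires division by polynomials in the quantum parameter, with no evident control on their zeros. Our results say that the underlying modules have no torsion at any such zero, unless it is a root of unity.

\subsection{Quantum algebra}

Write $q=A^4=e^{2\pi i\tau}$. The argument has three parts.

First, we embed $\Sk(M)$ in a quotient $Y/\sum E_iY$, where $Y$ is a module with simple fibres over an algebra of $q$-oscillators with lowering operators $E_i$. After localising to a quantum torus, $Y$ comes from a module with monomial relations by a sequence of cluster mutations.

Second, mutations are conjugations by Faddeev's dilogarithm, which treats $q$ and $\wt q=e^{2\pi i/\tau}$ alike. This yields a partner module with parameter $\wt q$, and an invertible meromorphic matrix solving the difference equations of both. Simplicity of $Y$ lets us compute $Y/\sum E_iY$ from points where this matrix is regular, and so from the partner.

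Third, $q$ only determines $\tau$ up to an integer. By the six exponentials theorem, we can choose $\tau$ so that $\wt q$ is transcendental. The partner is then defined over a field, and there is no room for torsion.

\subsection{Main result}

\begin{theorem}\label{thm:torsion}
Let $M$ be a compact oriented 3-manifold, with or without boundary. Every torsion element of $\Sk(M)$ is annihilated by a product of cyclotomic polynomials in $A$.
\end{theorem}

\begin{theorem}\label{thm:dim}
Let $M$ be closed, and let $A_0\in\C^\times$ not be a root of unity. Then the localisation of $\Sk(M)\otimes\C$ at $A-A_0$ is free of finite rank. In particular,
\[\dim_\C\Sk_{A_0}(M)=\dim_{\Q(A)}\Sk(M)\otimes\Q(A).\]
\end{theorem}

\begin{theorem}\label{thm:gluing}
The quantum gluing module of any ideal triangulation of a 3-manifold with toroidal boundary has only cyclotomic torsion over $\Q[q^{\pm1/2}]$.
\end{theorem}

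The gluing module is recalled in Section \ref{sec:gluing}. All three statements come from Theorem \ref{thm:core}.

\begin{remark}
We work in characteristic zero and away from roots of unity. We make no claim about integer torsion, or about which cyclotomic polynomials occur. Theorem \ref{thm:dim} is local: we do not claim that one finite set generates at all $A_0$.
\end{remark}

\subsection{Examples}

\begin{example}[Closed manifolds]
Any computation of a generic dimension now holds at each non-root of unity. For a closed surface $\Sigma_g$ of genus $g\ge2$, \cite{GM,DW} give $\dim\Sk_{A_0}(\Sigma_g\times S^1)=2^{2g+1}+2g-1$ at $A_0=2$, say, or at $A_0=(3+4i)/5$.
\end{example}

\begin{example}[Knots]
Let $x$ lie in the skein algebra of the boundary of a knot exterior, and let $p(A)\neq0$ have no cyclotomic factor. If $p(A)x$ lies in the peripheral ideal of \cite{FGL}, then so does $x$.
\end{example}

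\begin{example}[Holonomicity is not enough]
Over the quantum torus $XT=qTX$, the module $Y$ generated by a vector with $Xv=2v$ is holonomic, and simple whenever $q$ is not a root of unity. But $Y/(X-1)Y=\bigoplus_{j\in\Z}\Q[q^{\pm1}]/(2q^j-1)$ has non-cyclotomic torsion.
\end{example}

\subsection{Relation to other works}

The modular double is due to Faddeev \cite{Fad}. Fock and Goncharov \cite{FG} used his dilogarithm to represent a quantum cluster variety together with its dual, and Dimofte \cite{Dim} observed that it solves both the quantum gluing equations and their duals. Meromorphic matrices relating a $q$-difference equation to its $\wt q$-version are the subject of Garoufalidis and Wheeler \cite{GW}. Passing to $\wt q$ is also suggested by the Langlands duality conjecture of Ben-Zvi, Gunningham, Jordan and Safronov \cite{Jor}. We do not use that conjecture, and never identify the partner module with a skein module.

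Our cluster charts are those of Muller \cite{Mul}. In the language of \cite{BJ}, his algebras correspond to parabolic skein algebras with contractible $T$-regions. The change of chart in Section \ref{sec:annulus} is modelled on the description of difference operators on quantum matrices by $q$-oscillators, compare \cite{GZ}; a passage through $\mathrm{GL}_2$ also appears in \cite{JR}. For holonomic modules over quantum tori we follow Sabbah \cite{Sab}.

\subsection{Outline of paper}

Section \ref{sec:tori} constructs the partner module and the meromorphic matrix. Section \ref{sec:reductions} proves the general result on torsion and applies it to gluing equations. Section \ref{sec:skein} applies it to skein modules.

\section{Quantum tori and their modular doubles}\label{sec:tori}

\subsection{Coefficients}

Write $\ee(x)=e^{2\pi ix}$. Our theorems follow by base change when $A_0$ is transcendental, so fix an algebraic number $A_0\neq0$ which is not a root of unity.

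\begin{lemma}
There is $\tau_0$ with $\Re\tau_0>0$ and $\ee(\tau_0/4)=A_0$, such that $\ee(1/\tau_0)$ is transcendental.
\end{lemma}

\begin{proof}
Take $\tau$ with the first two properties. It is irrational, hence transcendental by the Gelfond--Schneider theorem. So the numbers $y_j=1/(\tau+4j)$, $j=0,1,2$, are linearly independent over $\Q$. By the six exponentials theorem \cite[Ch.~II]{Lang}, one of the numbers $\ee(y_j)$ and $\ee(\tau y_j)=\ee(y_j)^{-4j}$ is transcendental. Take $\tau_0=\tau+4j$.
\end{proof}

Let $\cO$ be the discrete valuation ring of germs of holomorphic functions of $\tau$ at $\tau_0$. Put $\varpi=\tau-\tau_0$ and $\cK=\Frac\cO$. The \emph{fibres} of an $\cO$-module $N$ are $N/\varpi N$ and $\cK N=\cK\otimes N$. For $r\in\Q$ put
\[q^r=\ee(r\tau),\qquad \wt q^{\,r}=\ee(r/\tau),\qquad A=q^{1/4},\qquad b=\sqrt\tau\quad(\Re b>0).\]
Then $q^r-1$ is a unit for $r\ne0$, and $\cO$ is faithfully flat over $\C[A^{\pm1}]_{(A-A_0)}$.

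Since $\wt q(\tau_0)$ is transcendental, the $\wt q^{\,r}$ generate a subfield of $\cO$ over $\overline\Q$. Extend it to a maximal subfield $\Bbbk\subset\cO$. By Hensel's lemma, evaluation at $\tau_0$ is an isomorphism $\Bbbk\cong\C$.

\subsection{Quantum tori}

Let $\Lambda$ be a lattice of rank $2n$ with a nondegenerate $\Q$-valued skew form $\omega$, and let $\Lambda^\vee$ be the dual lattice in $\Lambda_\R$. Define
\[\W=\bigoplus_{\gamma\in\Lambda}\cO X^\gamma,\quad X^\gamma X^{\gamma'}=q^{\omega(\gamma,\gamma')/2}X^{\gamma+\gamma'},\qquad\qquad \wt\W=\bigoplus_{\gamma\in\Lambda^\vee}\Bbbk\wt X^\gamma,\]
the latter with $\wt q$ in place of $q$. The fibres of $\W$, and $\wt\W$ itself, are simple noetherian domains. A finitely generated module over one of them is \emph{holonomic} if its degree filtration grows like $O(j^n)$. Holonomic modules have finite length, by Bernstein's inequality \cite{Sab}.

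\begin{lemma}\label{lem:ore}
Let $B\subset\W$ be a subalgebra and $x\in B$ a monomial. The powers of $x$ form an Ore set in $B$. If $I\subset B$ is an $\cO$-submodule with $xI,Ix\subset I$, then $\sum_j x^{-j}I=\sum_j Ix^{-j}$. If a $B$-module is generated by an eigenvector of $x$ with unit eigenvalue, then $x$ acts invertibly on each of its submodules.
\end{lemma}

\begin{proof}
Each element of $B$ is killed by a finite product $\prod_r(\operatorname{Ad}x-q^r)$, whose leading and constant coefficients are units. All three claims follow from this.
\end{proof}

Fix a rational Lagrangian $V_0\subset\Lambda_\R$. Let $R\subset\W$ and $\wt R\subset\wt\W$ be the commutative subalgebras spanned by the monomials in $V_0$. Write $\pr:\Lambda_\R\to\Lambda_\R/V_0$, and put $C=\pr\Lambda$ and $\wt C=\pr\Lambda^\vee$.

\begin{lemma}\label{lem:support}
Let $\wt N$ be a simple holonomic $\wt\W$-module, and let $\mathfrak p\subset\wt R$ be maximal among the annihilators of nonzero elements. Then $\mathfrak p$ defines a coset of a subtorus. The submodule $\wt N[\mathfrak p]$ killed by $\mathfrak p$ is torsion-free of finite rank over $\wt R/\mathfrak p$, and $\wt N$ is the direct sum of its distinct translates by monomials.
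\end{lemma}

\begin{proof}
Torsion-freeness is the maximality of $\mathfrak p$. Let $G\subset\wt C$ be the stabiliser of $\mathfrak p$. The translates indexed by $\wt C/G$ have distinct annihilators, so their sum is direct, and it is $\wt N$ by simplicity. Comparing growth gives $(n-\rk G)+\dim V(\mathfrak p)\le n$. But $V(\mathfrak p)$ is invariant under the Zariski closure of $\wt q^{\,G}$, which has dimension $\rk G$. So $V(\mathfrak p)$ is a coset of a subtorus and equality holds. The growth bound then bounds the rank.
\end{proof}

\paragraph{Mutations.} For $0\ne y\in\Lambda\cap\Lambda^\vee$, let $S$ be the Ore set generated by the elements $1+q^{j+1/2}X^y$, $j\in\Z$. There is an automorphism $\mu_y$ of $S^{-1}\W$ with
\[\mu_y(X^\gamma)=\prod_{j=1}^r(1+q^{j-1/2}X^y)\,X^\gamma\qquad\text{if }r=\omega(\gamma,y)\ge0 .\]
In particular $\mu_y(X^\gamma)=X^\gamma+X^{\gamma+y}$ if $r=1$. The same formulas define $\wt S$ and $\mu_y$ for $\wt\W$.

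A simple module $N'$ is a \emph{mutation} of a simple module $N$ if $S^{-1}N\ne0$, and $S^{-1}N'$ is the twist of $S^{-1}N$ by $\mu_y^{\pm1}$. If $N$ is holonomic and $S^{-1}N\neq0$, then $N'$ exists and is holonomic. Indeed, in a finitely generated submodule of the twist, the elements of degree $j$ have a common denominator of degree $O(j)$. So that submodule is holonomic, and contains a simple one.

\begin{definition}
A \emph{toric module} is the quotient of a quantum torus by the left ideal generated by the $X^\lambda-1$, for all lattice vectors $\lambda$ in a rational Lagrangian. A \emph{cluster module} is a simple $\cK\W$-module obtained from a toric module by finitely many mutations.
\end{definition}

\subsection{Joint solutions}

Choose real Darboux coordinates $\gamma=(\ell,s)$, with $\omega(\gamma,\gamma')=\ell'(s)-\ell(s')$. On functions of $u\in\C^n$ put
\[X^\gamma f(u)=\ee\big(b\ell(u)+b^2\ell(s)/2\big)\,f(u+bs),\]
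and define $\wt X^\gamma$ by replacing $b$ with $b^{-1}$. These are actions of $\W$ and $\wt\W$. They commute, because $\omega(\Lambda,\Lambda^\vee)\subset\Z$.

A \emph{tube} is a set $\{|\Re u_i|\le\rho\}$. Let $\cG$ be the space of entire functions for which all the norms
\[\|f\|_{\rho,a}=\sup_{|\Re u_i|\le\rho}|f(u)|\,e^{a|\Im u|}\]
are finite. It is preserved by real linear substitutions, by multiplication by $\ee(Q(u))$ for real quadratic forms $Q$, and by partial Fourier transforms along $i\R^n$. So the metaplectic group acts on $\cG$, and what follows does not depend on the Darboux coordinates.

Let $\cD$ be the $\cO$-module of germs at $\tau_0$ of holomorphic families of functionals on $\cG$, uniformly bounded by one norm $\|\cdot\|_{\rho,a}$. Such a family is \emph{carried} by the tube of radius $\rho$. A function of $(u,\tau)$ is \emph{tempered} on a tube if it is holomorphic and $O(e^{a|\Im u|})$ on a slightly larger tube, for some $a$, uniformly for $\tau$ near $\tau_0$.

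A tempered function defines an element of $\cD$ by integration over $i\R^n$, and the two actions extend to $\cD$ by transposition. A functional carried by a tube extends to all sufficiently decaying functions on a slightly larger tube, by Gaussian approximation. It can therefore be multiplied by any function tempered on its carrier.

\begin{proposition}\label{prop:joint}
For every cluster module $N$ there are a simple holonomic $\wt\W$-module $\wt N$ and a nonzero $\cK\W\otimes_\Bbbk\wt\W$-linear map $\Psi:N\otimes_\Bbbk\wt N\to\cK\cD$.
\end{proposition}

By Dixmier's lemma $\wt N$ is absolutely simple. So $N\otimes\wt N$ is simple, and $\Psi$ is injective.

\begin{proof}
For the toric module of the Lagrangian $\{s=0\}$, let $\wt N$ be the toric module of the same Lagrangian, and send $1\otimes1$ to $\delta_0$.

Now let $N'$ be a mutation of $N$ at $y$, and choose coordinates with $X^y=\ee(bu_1)$. The zeros of elements of $S$, and those of elements of $\wt S$, form the same family of hyperplanes
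\begin{equation}\label{eq:walls}
u_1\in\tfrac12(b+b^{-1})+b\Z+b^{-1}\Z .
\end{equation}
Since $\Re b^{\pm1}>0$, each element vanishes on only finitely many of them in a given tube. So for each tube and $p\in S$ there is $\wt p\in\wt S$ with $\wt p/p$ tempered, and conversely.

It follows that the $S$-torsion $T\subset\cK\cD$ equals the $\wt S$-torsion, and that $\wt S$ acts invertibly on $S^{-1}\cK\cD$. As $\Psi$ is injective and $N$ is $S$-torsion-free, $\wt N$ is $\wt S$-torsion-free. Let $\wt N'$ be its mutation at $y$.

Faddeev's function $\Phi$ is meromorphic in $(u_1,b)$, and satisfies
\[\Phi(u_1+b^{\pm1}/2)=\big(1+\ee(b^{\pm1}u_1)\big)\,\Phi(u_1-b^{\pm1}/2).\]
Its zeros and poles are of the form \eqref{eq:walls}, finitely many in each tube, and $\Phi^{\pm1}$ grows at most exponentially at the ends of a tube \cite{Fad,FG}. Hence $\psi\mapsto p^{-1}((p\Phi)\psi)$, for suitable $p\in S$, is an automorphism of $S^{-1}\cK\cD$. By the functional equations it intertwines $\mu_y$ on both algebras. So $\Phi^{\pm1}\Psi$ gives a nonzero map $N'\otimes\wt N'\to S^{-1}\cK\cD$. Its image is simple and meets $\cK\cD/T$, so it lies in $\cK\cD/T$.

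It remains to lift this map. As $N'$ is simple and $S$-torsion-free, there is an exact sequence of $\wt\W$-modules
\[0\to\Hom_{\cK\W}(N',\cK\cD)\to\Hom_{\cK\W}(N',\cK\cD/T)\to\Ext^1_{\cK\W}(N',T).\]
The last term is $\wt S$-torsion, because $T$ is and $\cK\W$ is noetherian. So the image of the simple $\wt S$-torsion-free module $\wt N'$ lies in the first term.
\end{proof}

\subsection{Meromorphic solutions}

Take coordinates with $V_0=\{s=0\}$. Then $R$ consists of functions with periods $b^{-1}\wt C$, and $\wt R$ of functions with periods $bC$.

We consider affine subspaces $\Aff\subset\C^n$ with a fixed rational direction and an offset holomorphic in $\tau$. Let $C',\wt C'$ be the sublattices parallel to $\Aff$, and $R',\wt R'$ the rings of restrictions to $\Aff$. For a module $N$, let $N_\Aff$ be the submodule killed by the functions vanishing on $\Aff$.

A vector is \emph{remote} if it is sufficiently far from each of finitely many hyperplanes through the origin. If $p\neq 0$ is a Laurent polynomial and $q_0$ is not a root of unity, then
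\begin{equation}\label{eq:remote}
p(q_0^{\,c})\ne0\qquad\text{for remote lattice vectors }c .
\end{equation}
To see this, use Kronecker's theorem to choose an absolute value with $|q_0|\ne1$ on the field generated by $q_0$ and the coefficients. Far from the hyperplanes orthogonal to differences of exponents, one term of $p$ dominates.

\begin{proposition}\label{prop:mero}
Let $N$ be a finitely generated, $\cO$-torsion-free $\W$-module, such that $\cK N$ is a cluster module and $N/\varpi N$ is simple. Let $\wt N$ be as in Proposition \ref{prop:joint}. There is a subspace $\Aff$, which may be replaced by any translate under $bC+b^{-1}\wt C$, with the following properties.
\begin{enumerate}
\item[(a)] $N=\bigoplus_{c\in C/C'}N_{\Aff+bc}$.
\item[(b)] $N_\Aff$ is $R'$-torsion-free, and its localisation at the prime $(\varpi)$ has a finite basis $n_1,\dots,n_r\in N_\Aff$. The $\wt R'$-module $\wt N_\Aff$ is torsion-free of rank $r$; let $\wt n_1,\dots,\wt n_r$ be independent in it. There is a pairing $\Psi$ of $N_\Aff$ and $\wt N_\Aff$ into meromorphic functions on $\Aff$, equivariant for all monomials preserving $\Aff$.
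\item[(c)] Let $u_0\in\Aff(\tau_0)$. For each remote $c\in C'$ there is $d\in\wt C'$ such that the matrix $\Psi(n_i\otimes\wt n_j)$ is holomorphic and invertible at $(u_0+bc+b^{-1}d,\tau_0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Rescale $\Psi$ by a power of $\varpi$, so that it maps $N\otimes\wt N$ into $\cD$ and is nonzero at $\tau_0$. It is then injective on both fibres.

\emph{Step 1: the support.} By Lemma \ref{lem:support}, $\mathfrak p$ is generated by elements $\ee(\lambda(u)/b)-\ee(\beta/b)$, where $\beta\in\cO$ and $\lambda$ runs over a basis of a saturated sublattice of $\Lambda^\vee\cap V_0$. Let $\wt n\in\wt N[\mathfrak p]$ be nonzero, let $n\in N$, and put $\psi=\Psi(n\otimes\wt n)$.

Each generator kills $\psi$. On the carrier of $\psi$ its zeros are finitely many hyperplanes $\lambda=\beta+jb$. Choose $m\geq1$ with $m\lambda\in\Lambda$. On these hyperplanes $X^{m\lambda}$ takes values $a q^{mj}$, whose differences are units. A finite product $\prod_j(X^{m\lambda}-aq^{mj})$ is therefore a tempered multiple of the generator. It kills $\psi$, and hence $n$.

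So $n$ is a sum of eigenvectors. If $n$ has eigenvalue $aq^{mj}$, the other factors act on $\psi$ by units, and the same divisibility gives $(\lambda-\beta-jb)\psi=0$. Taking $\Aff=\{\lambda=\beta\text{ for all these }\lambda\}$ we obtain (a). For $n\in N_\Aff$ the functional $\psi$ is the pushforward of one on $\Aff$. From now on we work on $\Aff$, whose direction we identify with $\C^k$ so that $\wt C'=\Z^k$.

\emph{Step 2: regularity.} Let $\wt n_1,\dots,\wt n_{\wt r}$ be a basis of $\wt N_\Aff$ over $\Frac\wt R'$. Let $\wt g$ be a common denominator for the matrices of the unit shifts and their inverses. Fix $n\in N_\Aff$, and let the $\psi_j=\Psi(n\otimes\wt n_j)$ be carried by the tube of radius $\rho$.

Given a large integer $a$, there is a product $\wt p$ of translates of $\wt g$ with the following property. For each $\epsilon\in\{\pm1\}^k$, the translate of $\psi=\wt p\psi_j$ by $a\epsilon/b$ is a combination of the $\psi_l$ with tempered coefficients. Thus $\psi$ has an extension $\psi_\epsilon$ carried by the tube of radius $\rho$ centred at $a\epsilon/b$. Put
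\[\kappa(w)=\prod_i\frac{e^{w_i^2}}{2\pi iw_i},\qquad F(u)=\sum_\epsilon\epsilon_1\cdots\epsilon_k\,\big\langle\psi_\epsilon,\kappa(\,\cdot-u)\big\rangle .\]
Then $F$ is tempered on every tube of radius less than $a\Re b^{-1}-\rho$.

For $f\in\cG$, the function $w\mapsto\int_{i\R^k}\kappa(w-u)f(u)\,du$ extends from each of the $2^k$ regions $\{\epsilon_i\Re w_i>0\}$ to an element of $\cG$, by moving the contour. By Cauchy's formula, the signed sum of these extensions is a fixed nonzero multiple of $f$. So a constant multiple of $F$ represents $\psi$.

Hence $\Psi$ takes values in meromorphic functions, which become tempered on any given tube after multiplication by translates of $\wt g$. By injectivity, both fibres of $N_\Aff$ are torsion-free over the corresponding fibres of $R'$. Their ranks satisfy $r_0\le r_\cK$, and $r_\cK<\infty$ by (a) and holonomicity.

\emph{Step 3: restriction to lines.} Consider either fibre. Choose a basis $n_i$ over the fraction field, and a common denominator $g$ for the basic shifts and their inverses. Let $\Psi(u)$ be the matrix $\Psi(n_i\otimes\wt n_j)$, and let $h$ be its generic rank. For $c\in C'$ and $d\in\wt C'$,
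\begin{equation}\label{eq:difference}
\Psi(u+bc)=B_c(u)\Psi(u),\qquad\Psi(u+b^{-1}d)=\Psi(u)\wt B_d(u).
\end{equation}
Here $B_c$ is a function $\ee(b\ell(u))$, with $\ell$ real, times a matrix invertible over $R'$ after inverting translates of $g$. Similarly for $\wt B_d$. So the column space of $\Psi$ has periods $b^{-1}\wt C'$, and its row space has periods $bC'$.

Call $s\in C'\cap\wt C'$ \emph{admissible} if it is orthogonal to no difference of exponents of $g$ or of $\wt g$. No translate of $g$ or $\wt g$ vanishes identically on a line with admissible direction. Fix $\tau$ and such a line $u=u_*+ws$, on which $G(w)=\bigwedge^h\Psi(u)$ is not identically zero. We claim:
\begin{quote}
$G$ has finitely many zeros in each strip $|\Re w|\le\rho$. The column space of $\Psi$ is rational in $\ee(bw)$, and the row space is rational in $\ee(w/b)$.
\end{quote}

Put $v=\log\|G\|$ and $w=x+it$. By Step 2, in any strip and for large $|t|$, the function $v$ is subharmonic and $v\le\mathrm{const}\cdot|t|$. The matrix $G$ has rank one. By \eqref{eq:difference}, $v(w+b)-v(w)$ depends only on $B_s$ and on the column space, and so has period $b^{-1}$.

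Let $\bar v$ be the convolution of $v$ with a smooth bump and with the uniform measures on the segments $[0,b]$ and $[0,b^{-1}]$. The periodicity says that the mixed derivative of $\bar v$ in the directions $b$ and $b^{-1}$ vanishes. With $\varphi=\arg b$, this reads $\cos^2\!\varphi\;\bar v_{xx}=\sin^2\!\varphi\;\bar v_{tt}$. Equivalently,
\[\bar v_{tt}=\cos^2\!\varphi\;\Delta\bar v .\]
So $\bar v$ is convex in $t$ for large $|t|$, with a linear upper bound. Hence $\bar v_t$ is bounded, and $\Delta v$ has finite mass at both ends of every strip.

This mass counts the zeros of $G$, together with the Fubini--Study areas swept out by the column and row spaces. A wide strip contains a fundamental domain for either period, and a holomorphic curve of finite area extends over a puncture. This proves the claim.

\emph{Step 4: the ranks agree.} Admissible directions span, and a separately rational meromorphic function is rational. So for fixed $\tau$ the column and row spaces are rational maps on the respective tori.

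For the generic fibre, one bound on the degree holds for uncountably many $\tau$. Such a bound is an analytic condition on $\tau$, so the column space is defined over $\Frac R'$. Its annihilator is a proper subspace of $\Frac R'\otimes N_\Aff$ stable under the shifts. Since $\cK N$ is simple, the annihilator is zero, and $r_\cK\le\wt r$.

The same argument for the row space at $\tau_0$, using simplicity of $\wt N$, gives $\wt r\le r_0$. Hence $r_0=r_\cK=\wt r=:r$, and $\Psi(u)$ is generically invertible at $\tau_0$. A torsion-free module of rank $r$ over a discrete valuation ring is free on any $r$ elements which are independent in the residue fibre. This proves (b).

\emph{Step 5: remote points.} Work at $\tau_0$. For $c\in C'$, choose $d$ within a bounded distance of $-|b|^2c$. Then $P=u_0+bc+b^{-1}d$ lies in a tube independent of $c$. If $c$ is remote, so is $d$, and $\Psi$ is holomorphic at $P$ by Step 2 and \eqref{eq:remote}.

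Suppose $\det\Psi(P)=0$. The admissible directions in the chamber of $c$ are Zariski dense. So we can choose one, $s$, such that $\det\Psi$ is not identically zero on $P+\C s$.

For $j,j'\ge0$, the vectors $c+js$ and $d-j's$ are joined to $c$ and $d$ by lattice paths which stay far from the hyperplanes. Along these paths the matrices in \eqref{eq:difference} are invertible, by \eqref{eq:remote}. So $\det\Psi$ vanishes at all the points $P+(jb-j'b^{-1})s$. Infinitely many of these lie in one strip, which contradicts Step 3. This proves (c).
\end{proof}

\section{Reductions of cluster modules}\label{sec:reductions}

\subsection{Oscillator algebras}

Let $z_1,\dots,z_m\in\Lambda\cap\Lambda^\vee\cap V_0$ and $t_1,\dots,t_m\in\Lambda$ satisfy $\omega(t_j,z_i)=\delta_{ij}$. For $c=\pr\gamma$ write $c_i=\omega(\gamma,z_i)$. Put
\[\ell_i=1+q^{-1/2}X^{z_i},\qquad E_i=\ell_iX^{-t_i},\qquad w_\gamma=\prod_i\ \prod_{0\le j<-c_i}\big(1+q^{-j-1/2}X^{z_i}\big)\cdot X^\gamma .\]
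The \emph{oscillator algebra} $\B\subset\W$ is generated by the $X^{t_i}$, the $E_i$, and the monomials orthogonal to all the $z_i$. It is spanned by the $w_\gamma$. Inverting the $X^{t_i}$ gives $\W$.

\begin{theorem}\label{thm:core}
Let $Y$ be a finitely generated, $\cO$-torsion-free $\B$-module with simple fibres, and put $N=\W\otimes_\B Y$. Suppose that $N/\varpi N\ne0$ and that $\cK N$ is a cluster module. Let $\phi_1,\dots,\phi_p$ be elements of the form $X^\lambda-\ee(r+r'\tau)$, with $\lambda\in\Lambda\cap V_0$ and $r,r'\in\Q$. Then
\[Q=Y\Big/\Big(\sum_iE_iY+\sum_j\phi_jY\Big)\]
is $\cO$-torsion-free. If $m=n$, it is also finitely generated over $\cO$.
\end{theorem}

\begin{proof}
The hypotheses imply that $Y\subset N$ and that Proposition \ref{prop:mero} applies to $N$. The quotient $Q$ is an $R$-module killed by the $\ell_i=E_iX^{t_i}$ and the $\phi_j$. By faithful flatness, it suffices to show that its analytic stalk at each point $(u_0,\tau_0)$ has no $\varpi$-torsion.

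We may assume that the stalk is nonzero. Then the $\ell_i$ and $\phi_j$ vanish at this point, and by (a) we can take $\Aff$ to pass through it. Let $O$ be the ring of holomorphic germs on $\Aff$ at $(u_0,\tau_0)$. The stalk of $N$ is the torsion-free $O$-module $V=O\otimes_{R'}N_\Aff$.

For $c=\pr\gamma$, let $Y_c\subset V$ be the $O$-span of the image of $X^\gamma Y$. The stalk of $Q$ is
\begin{equation}\label{eq:stalk}
Y_0\Big/\Big(\sum_i\ell_iY_{-\pr t_i}+\sum_j\phi_jY_0\Big).
\end{equation}
Put $\ell^{c,c'}=\prod_{i:\,c_i\ge0>c_i'}\ell_i$. Of the functions $1+q^{j-1/2}X^{z_i}$, only $\ell_i$ vanishes at our point. So if $c=\pr\gamma$ and $c'=\pr\gamma'$, then
\begin{equation}\label{eq:wall}
X^\gamma w_{\gamma'}\in O^\times\,\ell^{c,c+c'}X^{\gamma+\gamma'} .
\end{equation}

Choose a positive multiple $\delta$ of $\sum t_i$ such that $L=X^\delta\sum Rn_i$ lies in $Y$. Let $L_c$ be the $O$-span of the image of $X^\gamma L$. It vanishes unless $c$ lies in the coset $C_1=C'-\pr\delta$. Let $\mathfrak R\subset C_1$ consist of those $c$ for which $c+\pr\delta$ is remote.

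\emph{Step 1: remote points suffice.} We claim that $Y_c$ equals
\[Y_c^\infty=\sum_{c'\in\mathfrak R}\ell^{c,c'}L_{c'} .\]
The inclusion $Y_c^\infty\subset Y_c$ follows from \eqref{eq:wall}. Let $Y^\infty$ be the set of $y\in Y$ such that $X^\gamma y$ maps into $Y^\infty_{\pr\gamma}$ for every $\gamma$. This is a $\B$-submodule, by \eqref{eq:wall} and because $\ell^{c,c''}$ divides $\ell^{c,c'}\ell^{c',c''}$.

There is a finite set $F\subset\Lambda$ with $\pr F\subset C'$, such that each $c\in C_1$ satisfies $c+\pr\gamma'\in\mathfrak R$ for some $\gamma'\in F$. For $\gamma'\in F$, the factors of $w_{\gamma'}$ involve only those $z_i$ which are nonconstant on $\Aff$. So by (b), $w_{\gamma'}L$ and $L$ have the same localisation at $(\varpi)$. Hence some $y\in L$, not divisible by $\varpi$ in $N$, lies in $w_{\gamma'}L$ for all $\gamma'\in F$. By \eqref{eq:wall}, $y\in Y^\infty$.

Both fibres of $Y$ are simple, so both fibres of $Y/Y^\infty$ vanish. As $Y/Y^\infty$ is finitely generated, it is killed by a power of $\varpi$, and it is also $\varpi$-divisible. So it is zero, which proves the claim.

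\emph{Step 2: the stalk comes from $\Bbbk$.} The pairing $\Psi$ embeds $V$ in $\Frac O\otimes_{\wt R'}H$, where $H=\Hom_{\wt R'}(\wt N_\Aff,\Frac\wt R')$. Call an $O$-submodule \emph{constant} if it is spanned by an $\wt R'$-submodule of $H$. Sums of constant submodules are constant.

Let $c\in\mathfrak R$, let $\pr\gamma=c+\pr\delta$, and let $d=\pr\gamma'$ be given by (c). Up to a unit, the germ of $\Psi(X^\gamma n_i\otimes\wt X^{\gamma'}\wt n_j)$ at $u_0$ is the germ of $\Psi(n_i\otimes\wt n_j)$ at $u_0+b\pr\gamma+b^{-1}d$. This matrix is invertible. So $L_c$ is spanned by the basis dual to the $\wt X^{\gamma'}\wt n_j$, and is constant.

Each $\ell_i$ and each $\phi_j$ is a unit times $b\lambda(u)-r-r'\tau$ for some $r,r'\in\Q$. Choose $a\geq1$ with $a\lambda\in\Lambda^\vee$. Then it is also a unit times
\[\wt X^{a\lambda}-\ee(ar/\tau+ar')\in\wt R .\]
So multiplication by $\ell_i$ or $\phi_j$ preserves constant submodules.

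By Step 1, \eqref{eq:stalk} is therefore a quotient of two constant submodules. The ring $O$ is flat over $\cO\otimes_\Bbbk\wt R'$, so this quotient has the form
\[O\otimes_{\cO\otimes_\Bbbk\wt R'}\big(\cO\otimes_\Bbbk H'\big)\]
for an $\wt R'$-module $H'$. Since $\Bbbk$ is a field, $\varpi$ acts injectively on $\cO\otimes_\Bbbk H'$. By flatness it acts injectively on the stalk.

\emph{Step 3: finite generation.} By \eqref{eq:remote}, neighbouring remote vectors have the same $L_c$. So only finitely many distinct $L_c$ occur for $c\in\mathfrak R$, and $Y_0$ is finitely generated over $O$. If $m=n$, then $R/(\ell_1,\dots,\ell_n)$ is a finite product of copies of $\cO$. Hence $Q$ is a finite sum of stalks, each finitely generated over $\cO$.
\end{proof}

\subsection{Quantum gluing equations}\label{sec:gluing}

The quantum torus of an ideal triangulation has, for each tetrahedron, a unimodular pair of $q$-commuting generators $Z,Z''$. Let $Y$ be its quotient by the left ideal generated by the elements $Z''+Z^{-1}-1$. Each edge gives a relation $\phi_j=X^{\lambda_j}-c_j$ with $c_j\in\pm q^{\Z/2}$, and the $\lambda_j$ span an isotropic subspace \cite{NZ}. The \emph{quantum gluing module} is $Y/\sum\phi_jY$; see \cite{Dim,GY}.

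\begin{proof}[Proof of Theorem \ref{thm:gluing}]
For one tetrahedron the relation has the form $X^\gamma+X^{\gamma+y}=1$ with $\omega(\gamma,y)=1$. The corresponding module consists of the rational functions of $X^y$ with at most simple poles at $-q^{-j-1/2}$, $j\ge0$, and no other poles in $\C^\times$. It is $\cO$-torsion-free. Its fibres are absolutely simple, as one sees by comparing the zeros of a polynomial in a submodule with those of its shifts.

The relation reads $\mu_y(X^\gamma)=1$, so the generic fibre is a mutation of a toric module. The module $Y$ is a tensor product of such modules. Apply Theorem \ref{thm:core} with $m=0$, choosing $V_0$ to contain the $\lambda_j$.
\end{proof}

\section{Skein modules}\label{sec:skein}

All skein modules in this section have coefficients in $\cO$, so the Jones--Wenzl projectors exist.

We may assume that $M$ is connected. Attaching a 1-handle to $M$ induces an injection of skein modules, split by projecting to the trivial colour along the cocore. So we may also assume that $\partial M$ is connected or empty.

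Then $M$, minus a ball if it is closed, is obtained from $\Sigma\times I$ by attaching 2-handles. Here $\Sigma$ has genus $g\ge1$ and one boundary circle. There are $h\le g$ handles on top and $g$ on the bottom, and each family is attached along a non-separating system of curves. The closed case is $h=g$.

\subsection{Quantum cluster charts}

Mark two points on $\partial\Sigma$, dividing it into arcs $e_0$ and $e_\infty$. Muller's skein algebra is spanned by tangles in $\Sigma\times I$ ending over the marked points, modulo the Kauffman relations and the vanishing of contractible arcs. We invert $e_0$ and $e_\infty$, grade by the number of endpoints, and let $\cS$ be the part of degree zero.

For a triangulation $\triangle$, let $\Gamma\subset\Z^\triangle$ be the sublattice of vectors with sum zero. We use the name of an arc $x$ also for the vector $x-e_0\in\Gamma$. Let $4\omega$ be Muller's orientation form. The following facts are from \cite[\S\S6--7]{Mul}.
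\begin{itemize}
\item Inverting the arcs of $\triangle$ embeds $\cS$ in the quantum torus $\W_\triangle$ of $(\Gamma,\omega)$.
\item For an interior arc $x$, let $y_x$ be the suitably signed alternating sum of the sides of its quadrilateral. Then $\omega(x,y_x)=1$, and $y_x$ is orthogonal to all other arcs of $\triangle$. So $y_x\in\Gamma\cap\Gamma^\vee$.
\item The flip of $x$ is $X^\gamma+X^{\gamma+y_x}$, where $\gamma+x$ is the sum of two opposite sides. So flips change the chart by the mutations $\mu_{y_x}^{\pm1}$. Any two triangulations are related by flips.
\end{itemize}
A vector in the kernel of $\omega$ is orthogonal to each $y_x$, and so is a multiple of $e_\infty$. But $e_\infty$ pairs to $\pm1$ with an arc having both ends at one marked point. Hence $\omega$ is nondegenerate.

\begin{lemma}\label{lem:charts}
Every nonzero module over a fibre of $\cS$ has nonzero localisation in some chart $\W_\triangle$. The fibres of $\cS$ are simple algebras.
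\end{lemma}

\begin{proof}
We invert arcs one at a time. Suppose that a set of disjoint arcs, not yet a triangulation, acts invertibly on a nonzero module. We keep the cut surface connected until it becomes a polygon.

Join two distinct sides of the cut surface by a band. Choose the band non-separating if the cut surface is not a union of polygons, and otherwise let it join non-adjacent sides of a polygon. Its diagonals $x,x'$ are related by a flip, and one term $P$ of their exchange relation is invertible. Up to powers of $q$, and possibly replacing $q$ by $q^{-1}$, we have
\[x'x=P(1+q^{-1/2}X^y),\qquad x^jx'^j=P^j\prod_{l=1}^j(1+q^{l-1/2}X^y).\]
If $x$ does not act locally nilpotently, invert it. Otherwise $xv=0$ for some $v\ne0$. Then $X^yv=-q^{1/2}v$, so $x^jx'^jv\ne0$ for all $j$, and we invert $x'$. This proves the first statement.

By Lemma \ref{lem:ore}, a nonzero ideal generates a two-sided ideal in each chart, which must be the unit ideal. So the quotient vanishes in every chart, and is zero.
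\end{proof}

Let $J^+\subset\cS$ be the right ideal spanned by slides over the top handles, and $J^-$ the left ideal spanned by slides over the bottom handles. Put
\[Q_M=\cS/(J^++J^-).\]

\begin{lemma}\label{lem:embed}
The skein module of $M$ embeds in $Q_M$.
\end{lemma}

\begin{proof}
Attaching 2-handles imposes exactly the slide relations. So $Q_M$ is the degree zero part of the localised module of tangles in $M$ ending on the two marked intervals.

On the bottom, $e_\infty$ is isotopic to $e_0$. Both arcs $q$-commute with tangles, so they act proportionally once the number of ends on each interval is fixed. It therefore suffices to show that $e_0^j$ is injective on links. Joining the $j$ ends on one interval to those on the other through a Jones--Wenzl projector is well defined, since the projector kills contractible arcs. It sends $e_0^jL$ to a unit multiple of $[j+1]L$, and the quantum integer $[j+1]$ is a unit.
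\end{proof}

\paragraph{Adapted triangulations.} Cut $\Sigma$ along the top curves. Separate the $2h$ resulting holes by disjoint arcs $e_1,\dots,e_{2h}$ joining the two marked points, so that the two feet of each handle are consecutive. These arcs divide $\Sigma$ into $h$ annuli, each with two marked points on either boundary circle, and a surface $\Sigma'$ bounded by $e_{2h}$ and $e_\infty$. If $h=g$, then $\Sigma'$ is absent and $e_{2h}=e_\infty$.

Triangulate each annulus by a zigzag $x_1,\dots,x_4$, and choose any triangulation of $\Sigma'$. We call all arcs other than the $x_i$ \emph{frozen}. They miss the top curves, so left multiplication by them preserves $J^+$. In this way the algebra of $\Sigma'$ acts on $Q_M$, and each $X^{e_j}$ acts as the identity.

The bottom of $\Sigma\times I$ is the top of $\overline\Sigma\times I$, whose algebra is $\cS^{op}$. We choose an adapted triangulation for it too. Let $\cS_{loc}$ be the localisation of $\cS\otimes\cS^{op}$ at the frozen arcs of both triangulations. Put
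\[P=\cS_{loc}/(J^+,J^-)\cS_{loc},\qquad Y_{loc}=\cS_{loc}\otimes_{\cS\otimes\cS^{op}}\cS .\]
By Lemma \ref{lem:ore}, the localisation of $Q_M$ at the frozen arcs is $P\otimes_{\cS_{loc}}Y_{loc}$.

Let $\varnothing\in P$ be the class of $1$. The quantum torus of $\Sigma'$ acts freely on $\varnothing$. Indeed, attaching dual 2-handles underneath turns $\Sigma\times I$ with its top handles into $\Sigma'\times I$. This gives a left inverse to the map from the algebra of $\Sigma'$ to $\cS/J^+$, and localisation is exact.

The exchange quiver of the unfrozen arcs is a union of bipartite 4-cycles, and so is acyclic. By \cite[\S7]{BZ} its upper cluster algebra, which contains $\cS_{loc}$, is generated by the frozen torus, the $x_i$ and their flips $x_i'$. So these elements generate $\cS_{loc}$.

\subsection{The annulus}\label{sec:annulus}

We carry out the following construction in each of the $h+g$ annuli. Indices are modulo $4$, and $\epsilon_i=(-1)^{i-1}$. Let $f_i$ be the boundary arc between $x_i$ and $x_{i+1}$; it is one of the $e_j$. After a shift of labels, the vectors $y_i=y_{x_i}$ are
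\[y_i=\epsilon_i(f_{i-1}+f_i-x_{i-1}-x_{i+1}),\qquad\omega(x_j,y_i)=\delta_{ij}.\]
Put $\nu=x_1+x_3-x_2-x_4$. Since $2\nu=\sum y_i$, we have $\omega(x_j,\nu)=\frac12$.

Adjoin an orthogonal plane $\Z d\oplus\Z\zeta$ with $\omega(d,\zeta)=-1$. Let $\Lambda$ be the resulting lattice, formed from both triangulations and all these planes. Let $\cC$ be the tensor product of $\cS_{loc}$ with the quantum tori of the planes. Define
\begin{gather*}
\eta=y_1+y_2+\zeta=\nu+\kappa,\qquad\text{where }\kappa=f_4-f_2+\zeta,\\
(t_1,t_2,t_3,t_4)=(x_1+d,\ x_2+d,\ x_3,\ x_4),\qquad(z_1,z_2,z_3,z_4)=(y_1,\ y_2-\eta,\ y_3,\ y_4-\eta).
\end{gather*}
Then $\eta,z_i\in\Lambda\cap\Lambda^\vee$, and direct substitution gives
\[\omega(t_j,\eta)=0,\qquad\omega(y_i,\eta)=-\epsilon_i,\qquad\omega(t_j,z_i)=\delta_{ij},\qquad\omega(z_i,z_j)=0 .\]
The $t_i$, $z_1$, $\zeta$ and the frozen arcs generate $\Lambda$. The vectors $\zeta=-z_1-z_2$, $f_1-f_3$ and $f_4-f_2$ lie in the rational span of the $z_i$. Hence so do all the $e_j$.

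Let $\W$ be the chart with monomials $\hat X^\gamma=\mu_\eta(X^\gamma)$, mutating in all annuli. Thus $\hat X^\gamma=X^\gamma$ if $\omega(\gamma,\eta)=0$, and $\hat X^\gamma=X^\gamma+X^{\gamma+\eta}$ if $\omega(\gamma,\eta)=1$. If $\omega(\gamma,\eta)=-1$, then $X^\gamma=\hat X^\gamma+\hat X^{\gamma+\eta}$. Let $\B\subset\W$ be the oscillator algebra of the $t_i$ and $z_i$, and let $V_0$ be any rational Lagrangian containing the $z_i$.

With $\gamma_i=x_{i-1}+x_{i+1}-t_i$ and $s_i=x_{i+2}+x_i-t_i$, put
\begin{align*}
D&=X^d=\hat X^d+\hat X^{d+\eta},\\
D'&=X^{-y_1}+X^{y_2+\zeta}=\hat X^{-z_1},\\
G_i&=X^{\gamma_i}+X^{\gamma_i+\epsilon_iy_i}+X^{\gamma_i+\epsilon_i\eta}=x_i'X^{x_i-t_i}+X^{s_i+\epsilon_i\kappa}.
\end{align*}
Since $\omega(\gamma_i,\eta)=1$, we have $G_i=\hat X^{\gamma}+\hat X^{\gamma+z_i}$, where $\gamma=\gamma_i$ for odd $i$ and $\gamma=\gamma_i-y_i$ for even $i$. In both cases $\gamma+t_i$ is a combination of $z_i$'s and $e_j$'s. So $G_i$ is a unit of $R$ times $E_i$. Also $D\in\B$, because $d$ and $d+\eta$ pair non-negatively with the $z_i$.

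Let $\cE$ be the algebra generated by $X^{t_i}$, $G_i$, $D$, $D'$, $X^{\pm\zeta}$ and the frozen torus. It lies in both $\cC$ and $\B$. Each of $D,D'$ is a monomial in a chart containing $\cE$, so Lemma \ref{lem:ore} applies to both. Comparing generators,
\begin{equation}\label{eq:two}
\cE[D^{-1}]=\cC,\qquad\cE[D'^{-1}]=\B .
\end{equation}

Let $P^+=P\otimes\cO[D^{\pm1}]$ be the right $\cC$-module in which each $X^\zeta$ acts on $\varnothing$ by $q^{-1}$. Let $F$ be the quotient of $\B$ by the right ideal generated by the $E_i$ and the $X^{e_j}-1$.

\begin{lemma}\label{lem:fock}
There is an isomorphism $P^+\cong F\otimes_\cE\cC$.
\end{lemma}

\begin{proof}
Once the handles are attached, each $e_j$ is isotopic to $e_0$, so $\varnothing X^{e_j}=\varnothing$. The arc $x_i'$ is the image of $x_{i+2}$ under a Dehn twist along the attaching curve, whose direction alternates with $i$. Across the handle, this twist only changes the framing. So $\varnothing x_i'=\alpha^{\epsilon_i}\varnothing X^{x_{i+2}}$ for a scalar $\alpha$.

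Multiply on the right by $X^{x_i}$, for $i=1,2$. Writing $m_1=\varnothing X^{x_1+x_3}$ and $m_2=\varnothing X^{x_2+x_4}$, and using $\omega(x_j,\nu)=\frac12$, the exchange relations give
\[\alpha q^{-1/4}m_1=m_2+q^{-1/2}\varnothing,\qquad\alpha^{-1}q^{1/4}m_2=m_1+q^{1/2}\varnothing .\]
As $\varnothing$ is not torsion, these force $\alpha=-q^{-3/4}$.

We have $\omega(s_i,\kappa)=\omega(s_i,\eta)-\omega(s_i,\nu)=\frac12$ and $\varnothing X^\kappa=q^{-1}\varnothing$. Hence $\varnothing X^{s_i+\epsilon_i\kappa}=q^{-3\epsilon_i/4}\varnothing X^{s_i}$, and
\[\varnothing G_i=0,\qquad\varnothing D'=m_2+q^{-1}m_1=-q^{-1/2}\varnothing .\]
By Lemma \ref{lem:ore} and \eqref{eq:two}, $\varnothing\cE$ is a $\B$-module. It is a quotient of $F$.

The module $F$ is spanned by the classes of $X^aX^{\sum c_it_i}$, with $c_i\ge0$ and $a$ in the lattice of $\Sigma'$. Consider a linear relation among their images. Different $c$ have different eigenvalues under the $\hat X^{z_i}$, with unit differences, so we may assume that only one $c$ occurs. Multiplying by $\prod E_i^{c_i}$ introduces only units $1-q^j$ and powers of $q$, and gives a relation among the $\varnothing X^a$. These are independent. So $F\cong\varnothing\cE$, and inverting the elements $D$ gives the lemma.
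\end{proof}

\subsection{Proof of the main result}

Let $Y^+=Y_{loc}\otimes\cO[X^{\pm\zeta}]$ be the left $\cC$-module in which each $D$ fixes $1\in\cO[X^{\pm\zeta}]$. Put $Y=\B\otimes_\cE Y^+$. By Lemma \ref{lem:fock},
\begin{equation}\label{eq:model}
P\otimes_{\cS_{loc}}Y_{loc}=P^+\otimes_\cC Y^+=F\otimes_\B Y=Y\Big/\Big(\sum_iE_iY+\sum_j(X^{e_j}-1)Y\Big).
\end{equation}

\begin{proposition}\label{prop:hyp}
The module $Y$ satisfies the hypotheses of Theorem \ref{thm:core}.
\end{proposition}

\begin{proof}
The bimodule $\cS$ is cyclic and $\cO$-torsion-free, and has simple fibres by Lemma \ref{lem:charts}. Ore localisation preserves these properties, provided that the fibres stay nonzero. They also survive restriction from $\cC$ to $\cE$, because each $D$ acts diagonalisably on $Y^+$ with unit eigenvalues.

Let $\triangle^\pm$ be the top and bottom triangulations. For any triangulation $\triangle$, put
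\[N_\triangle=\big(\W_\triangle\otimes_\cS\W_{\triangle^-}\big)\otimes\cO[X^{\pm\zeta}].\]
The first factor maps onto a nonzero submodule of the skew field of fractions of $\cS$, and the same holds in each fibre. So the fibres of $N_\triangle$ are nonzero, hence simple. The same argument shows that they stay nonzero after the localisation belonging to a flip.

For $\triangle=\triangle^-$ the first factor is the diagonal bimodule, so $\cK N_{\triangle^-}$ is toric. Flipping from $\triangle^-$ to $\triangle^+$ shows that $\cK N_{\triangle^+}$ is a cluster module.

Since $X^\eta=X^{y_1+y_2}X^\zeta$, a leading term argument in the $X^\zeta$ shows that the elements $1+q^{j+1/2}X^\eta$ act injectively on both fibres of $N_{\triangle^+}$. Let $N=\W\otimes_\B Y$. After inverting these elements, $N$ and $N_{\triangle^+}$ become the same localisation of $Y^+$. So the fibres of $Y$ and $N$ are nonzero, hence simple. Changing charts one annulus at a time exhibits $\cK N$ as an iterated mutation of $\cK N_{\triangle^+}$.
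\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
Suppose that the kernel of $\varpi$ on $Q_M$ is nonzero. It is a module over the special fibre of the algebra of $\Sigma'$. By Lemma \ref{lem:charts}, we can triangulate $\Sigma'$ so that this kernel survives localisation at the frozen arcs. If $h=g$ there is nothing to choose.

Then \eqref{eq:model} has $\varpi$-torsion, which contradicts Theorem \ref{thm:core} and Proposition \ref{prop:hyp}. So $Q_M$ is torsion-free, and by Lemma \ref{lem:embed} so is $\Sk(M)\otimes\cO$. By faithful flatness, $\Sk(M)$ has no torsion at $A_0$. This holds for every algebraic $A_0\neq0$ which is not a root of unity, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Here $h=g$, so \eqref{eq:model} is $Q_M$ itself. The lattice $\Lambda$ has rank $16g$, and there are $8g$ vectors $z_i$. Thus $m=n$, and $Q_M$ is finitely generated and torsion-free over $\cO$. Its submodule $\Sk(M)\otimes\cO$ is therefore free of finite rank. This descends to $\C[A^{\pm1}]_{(A-A_0)}$ by faithful flatness, and comparing the two fibres gives the equality of dimensions.
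\end{proof}

\end{document}
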